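\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\inst}{\mathbb{I}}
\newcommand{\feas}{\mathcal{F}}
\newcommand{\mc}{\mathcal{M}}
\newcommand{\mset}{\mathbb{M}}
\newcommand{\dist}{\mathcal{D}}
\newcommand{\comgap}{\mathrm{ComGap}}
\newcommand{\thrgap}{\mathrm{ThrGap}}
\newcommand{\thr}{\mathrm{Thr}}
\newcommand{\expost}{\mathrm{ExPost}}
\newcommand{\freeorder}{\mathrm{FreeOrder}}
\newcommand{\opt}{\mathrm{Opt}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title{Commitment Gap via Threshold Gap}
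\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Costly Information Combinatorial Selection (CICS), each alternative is explored through its own Markov decision process, and the goal is to select a feasible set that maximizes value minus exploration costs. A \emph{committing policy} fixes the action at every state of every process in advance, and the \emph{commitment gap} is the fraction of the optimal utility that such policies can guarantee. Chawla, Christou and Dang proved that this fraction is at least $1-\frac1e$ under matroid constraints.

We characterize the commitment gap of every matroid. It equals the best ratio of a prophet inequality in which each element receives one threshold, chosen in advance. For single selection this is exactly the order-selection prophet inequality, so a recent theorem of Peng and Tang places the commitment gap between $0.745$ and $0.7455$. For arbitrary matroids we prove a new prophet inequality with ratio $0.7$. The commitment gap of every matroid is therefore at least $0.7$, and a $(0.7-\eps)$-approximate committing policy can be computed in polynomial time. The same inequality raises the free-order matroid prophet inequality from about $1-\frac1e$ to $0.7$.
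\end{abstract}

\section{Introduction}

The Pandora's Box problem of \citet{W79} asks how to choose among alternatives whose values can be learned only at a cost. Costly Information Combinatorial Selection (CICS), due to \citet{CCHS24} and \citet{BLW25}, is a broad generalization. Every alternative is a Markov decision process (MDP) with costly actions, and a feasible set of alternatives is selected at the end. The best action in one MDP generally depends on the states of all the others. \emph{Committing policies} give up this dependence: they fix the action at each state beforehand, and later decide only which MDP to advance and what to accept. The \emph{commitment gap} is the worst-case ratio between the best committing policy and the best policy.

\citet{CCD25} showed that the commitment gap is at least $1-\frac1e\approx0.632$ for every matroid. Their benchmark is an ex ante relaxation, against which $1-\frac1e$ cannot be improved, even for single selection. The best upper bound we know of for the gap itself is $0.8$ \citep{BK19}.

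In this paper {\bf we determine the commitment gap of every matroid in terms of a problem with free information, and we use this to move both bounds}. We prove three results.
\begin{enumerate}
\item The commitment gap of any matroid equals its \emph{threshold gap}, defined below (Theorem~\ref{thm:equal}).
\item For single selection, the commitment gap equals the optimal ratio of the order-selection prophet inequality. It therefore lies in $[0.745,0.7455]$ (Corollary~\ref{cor:single}).
\item For every matroid, the commitment gap is at least $0.7$ (Corollary~\ref{cor:matroid}), and $0.7-\eps$ is attainable in polynomial time (Theorem~\ref{thm:compute}).
\end{enumerate}
Table~\ref{tab:results} compares these bounds with earlier ones. All ratios are stated as numbers at most $1$.

\subsubsection*{The Threshold Gap}

Take independent nonnegative values $X_1,\dots,X_n$. Before seeing them, choose a probability $q_i$ for each element. Replace $X_i$ by its conditional mean on its top $q_i$ quantiles when it lands there, and by zero otherwise. Now compare the expected maximum weight of a feasible set after and before this replacement. The threshold gap is the ratio that the best choice of $q$ can guarantee.

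One direction of our characterization replaces the ex ante relaxation by Whittle's upper bound on the optimum. That bound is the value of a prophet who faces one surrogate distribution per MDP. A single threshold on this distribution can be simulated by a commitment, so any guarantee for thresholds carries over to committing policies.

\subsubsection*{Ascending Tests and the Upper Bound}

For the other direction we need MDPs in which an adaptive policy earns as much as the prophet, while a commitment is worth only one threshold. We let the policy test an element against higher and higher thresholds. A failed test destroys the element, and at any time the policy may stop and take the conditional mean. An adaptive policy runs an ascending auction and tests an element only while the survivors can replace it. It never destroys anything it needs. A commitment must choose its stopping point without looking at the other elements.

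\subsubsection*{Beyond $1-\frac1e$ on Every Matroid}

Our main technical result is that the threshold gap of every matroid is at least $0.7$. The proof uses two lower bounds on the expected rank of a random set. The first says that the prophet's selection probabilities lie in the matroid polytope; on its own it yields $1-\frac1e$. The second says that the prophet's \emph{conditional} selection probabilities can be realized by a rule that sees independent values. This second bound is strongest on elements that the prophet almost always takes when their value is high, which is where the first is weakest.

The two bounds can be mixed because expected rank is concave under Poisson sampling \citep{DRY11}. The mixture is a sum over elements, so thresholds can be designed for one element at a time. What remains is a one-dimensional inequality, which we prove by hand.

\subsubsection*{Computational Considerations}

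The surrogate distributions are approximated using the linear program of \citet{CCD25}, and the prophet's selection probabilities are estimated by sampling. The resulting policy visits the MDPs in a fixed order and never returns to one that it has left.

\subsubsection*{What Remains Open}

The strongest statement one could hope for is that the worst commitment gap over all matroids is the Hill--Kertz constant $\Gamma_\star\approx0.74544$. We prove the upper bound $\Gamma_\star$, but not a matching lower bound. For general matroids the interval $[0.7,\Gamma_\star]$ remains. For single selection, closing the last $4.5\times10^{-4}$ is equivalent to settling the order-selection prophet inequality. We do not improve the bounds of \citet{CCD25} for constraints other than matroids.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|c|c|}
\hline
& \multicolumn{2}{c|}{Previously} & \multicolumn{2}{c|}{Now}\\ \cline{2-5}
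& lower & upper & lower & upper\\ \hline
Commitment gap, single selection & $1-\frac1e$ & $0.8$ & $\mathbf{0.745}$ & $\mathbf{0.7455}$\\ \hline
Commitment gap, matroids & $1-\frac1e$ & $0.8$ & $\mathbf{0.7}$ & $\mathbf{0.7455}$\\ \hline
Free-order prophet inequality, matroids & $1-\frac1e+10^{-6}$ & $0.7455$ & $\mathbf{0.7}$ & $0.7455$\\ \hline
\end{tabular}
\caption{Worst-case ratios over each family of constraints. New bounds are in bold.}
\label{tab:results}
\end{table}

\subsection{References for Table~\ref{tab:results}}

The bounds of $1-\frac1e$ on the commitment gap are from \citet{CCD25}. The bound $0.8$ comes from a two-box instance of Pandora's Box with optional inspection \citep{BK19}. For the free-order matroid prophet inequality, $1-\frac1e$ follows from \citet{Y11}. The best guarantee we know of is $1-\frac1e+1.14\cdot10^{-6}$, which \citet{EH26} prove even for a random order. The constant $\Gamma_\star<0.7455$ is due to \citet{HK82} and \citet{K86}. The entry $0.745$ combines our characterization with a computer-assisted theorem of \citet{PT26}. None of our other bounds relies on a computer.

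\subsection{Related Work}

\subsubsection*{Combinatorial Selection with Costly Information}

\citet{BLW25} introduced the ex ante relaxation of CICS and obtained a $\frac12$-approximation for matroids. \citet{CCD25} improved this to $1-\frac1e$ with a committing policy, and we use their linear program for a single MDP. Our upper bound on the optimum is the Whittle integral \citep{W80,BS13}. Its formulation through surrogate values is due to \citet{CCHS24}, who work with acyclic MDPs. We include a short proof that allows cycles.

\subsubsection*{Order Selection and Threshold Testing}

For a single item, \citet{PT22} and \citet{BC23} obtained order-selection ratios of $0.7251$ and $0.7258$. \citet{PT26} reached $0.7389$ analytically and $0.74500001$ with a computer-assisted certificate. These works choose random thresholds so that each item receives a fixed fraction of its allocation under the prophet, and then show that the required probability mass, the \emph{load}, is at most one. We borrow this design principle. Their analyses use the product formula for the probability that no item has been accepted, and our mixed rank bound takes the place of that formula.

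\citet{HS23} study a model in which each variable is tested against one threshold. They observe that non-adaptive tests of i.i.d.\ variables are governed by the i.i.d.\ prophet inequality. Lemma~\ref{lem:free} is an observation of the same kind. The adaptive policy in our upper bound is the reverse greedy algorithm that underlies ascending auctions for matroids \citep{BVSV11}.

\subsubsection*{Matroid Prophet Inequalities}

Visiting elements in decreasing order of a precomputed value is the greedy posted-price rule of \citet{CHMS10} and \citet{Y11}. \citet{EH26} also use the concavity theorem of \citet{DRY11} to beat $1-\frac1e$. In addition they obtain $0.6767$ for i.i.d.\ values in any fixed order. Their thresholds adapt to earlier acceptances, and our application needs thresholds that do not.

\subsection{Organization}

Section~\ref{sec:cics} defines CICS and bounds its optimum. Section~\ref{sec:bcs} defines the threshold gap, and Section~\ref{sec:relate} shows that it equals the commitment gap. Section~\ref{sec:matroid} proves the bound of $0.7$. Section~\ref{sec:compute} makes it efficient.

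\section{Notation}

The ground set is $[n]$, and $\feas\subseteq2^{[n]}$ is a downwards-closed constraint that contains a nonempty set. When $\feas$ is a matroid, $r$ denotes its rank function. For $p\in[0,1]^n$, we write $R(p)$ for the expected rank of a set that contains each $i$ independently with probability $p_i$. We use three standard facts about matroids with weights $w\ge0$. The greedy algorithm finds a maximum-weight basis. So does reverse greedy, which scans elements from lightest to heaviest and deletes each one that is spanned by the other remaining elements. The maximum weight equals $\int_0^\infty r(\{i:w_i>z\})\dd z$.

All distributions are nonnegative with finite mean, and $\dist=D_1\times\dots\times D_n$. We write $X_i\sim D_i$ as $X_i=g_i(U_i)$, where $g_i$ is nonincreasing and the $U_i$ are independent and uniform on $[0,1]$. Let
\[
h_{D_i}(q)=\int_0^qg_i(u)\dd u,\qquad F_{D_i}(q)=\frac{h_{D_i}(q)}{q},\qquad F_{D_i}(0)=0 .
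\]
Thus $F_{D_i}(q)$ is the mean of the top $q$ quantiles, and it is nonincreasing on $(0,1]$.

\section{Combinatorial Selection with Costly Information}\label{sec:cics}

We use the model of \citet{CCD25}. An instance $\inst=(\feas,\mset)$ has a finite MDP $\mc_i$ for each $i\in[n]$, and these may contain cycles. Each MDP starts at a root state. An action $\alpha$ at a non-terminal state $s$ costs $c(\alpha)\ge0$ and leads to state $s'$ with probability $\Pi(s,\alpha,s')$. A terminal state $t$ has no actions and has a value $v(t)$.

A policy repeatedly chooses an MDP and an action in it, and it halts with probability one. On halting it accepts a set in $\feas$ whose MDPs are all at terminal states. Its utility is the expected accepted value minus the expected cost. The optimal utility is $\opt(\inst)$.

\subsection*{Committing Policies}

A \emph{commitment} assigns a distribution over actions to every non-terminal state of every MDP. A policy is \emph{committing} if it draws all of its actions from one commitment.

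\begin{definition}[Commitment Gap]
If $\opt(\inst)>0$, then $\comgap(\inst)$ is the best utility of a committing policy divided by $\opt(\inst)$. We write $\comgap(\feas)$ for the infimum over all such instances with constraint $\feas$.
\end{definition}

\subsection*{Local Policies and Surrogate Values}

A \emph{local policy} plays one MDP $\mc$ on its own, and either accepts a terminal state or walks away. Let $h_\mc(q)$ be the best utility of a local policy that accepts with probability at most $q$.

\begin{lemma}[{\citealp[Lemmas 6.2 and 6.4]{CCD25}}]\label{lem:local}
Given $\mc$ and $q$, a linear program of polynomial size yields $h_\mc(q)$ together with a committing local policy that has utility $h_\mc(q)$ and accepts with probability at most $q$.
\end{lemma}

The function $h_\mc$ is nondecreasing, and it is concave because local policies can be mixed. It satisfies $0\le h_\mc(q)\le q\max_tv(t)^+$. Hence there is a bounded nonnegative distribution $D$ with $h_D=h_\mc$, namely the law of $h_\mc'(U)$ for uniform $U$. We call it the \emph{surrogate distribution} of $\mc$. We write $\dist^*$ for the product of the surrogate distributions of an instance.

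\begin{lemma}[Whittle's bound]\label{lem:whittle}
Every instance satisfies $\opt(\inst)\le\E_{X\sim\dist^*}\big[\max_{S\in\feas}\sum_{i\in S}X_i\big]$.
\end{lemma}

\begin{proof}
Let $W_i(s)$ have the surrogate distribution of $\mc_i$ rooted at state $s$, independently across $i$. For $y\ge0$,
\[
\E\big[(W_i(s)-y)^+\big]=\max_q\big(h_{W_i(s)}(q)-qy\big)
\]
is the best utility of a local policy that starts at $s$ and pays a fee $y$ upon accepting. Such a policy may begin with any available action $\alpha$, so
\begin{equation}\label{eq:bellman}
\E\big[(W_i(s)-y)^+\big]\ge-c(\alpha)+\sum_{s'}\Pi(s,\alpha,s')\,\E\big[(W_i(s')-y)^+\big].
\end{equation}

Define $\Phi(s_1,\dots,s_n)=\E\big[\max_{S\in\feas}\sum_{j\in S}W_j(s_j)\big]$. Fix the values of all elements except $i$. The maximum then either does not depend on $W_i$, or has the form $K+(W_i-y)^+$. Here $y\ge0$ because $\feas$ is downwards closed. By~\eqref{eq:bellman}, $\Phi$ minus the accumulated cost is a supermartingale under every policy.

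At a terminal state $t$ we have $W_i(t)=v(t)^+$, so $\Phi$ is at least the value accepted on halting. Since $\Phi$ is bounded and costs are nonnegative, optional stopping bounds the utility of any policy by the initial value of $\Phi$.
\end{proof}

\section{Bayesian Combinatorial Selection}\label{sec:bcs}

An instance of Bayesian Combinatorial Selection (BCS) is a pair $(\feas,\dist)$, and information in it is free. The prophet's value is $\expost(\feas,\dist)=\E\big[\max_{S\in\feas}\sum_{i\in S}X_i\big]$.

\begin{definition}[Threshold Gap]
For $q\in[0,1]^n$, let $\dist^q$ be the product distribution in which element $i$ has value $F_{D_i}(q_i)$ with probability $q_i$, and value $0$ otherwise. Define
\[
\thr(\feas,\dist)=\sup_q\expost(\feas,\dist^q),\qquad
\thrgap(\feas)=\inf_{\dist}\frac{\thr(\feas,\dist)}{\expost(\feas,\dist)},
\]
where the infimum is over $\dist$ with $\expost(\feas,\dist)>0$.
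\end{definition}

\begin{fact}\label{fact:finite}
The infimum is unchanged if $\dist$ is required to have finite support.
\end{fact}

\begin{proof}
Round each value down to a finite grid. This cannot increase $\thr$, and it decreases $\expost$ by an arbitrarily small amount.
\end{proof}

Let $\feas$ be a matroid, and sort the elements in decreasing order of $F_{D_i}(q_i)$. Let $\eta_i(q)$ be the probability that $i$ is not spanned by a set containing each earlier element $j$ independently with probability $q_j$. Since greedy is optimal,
\begin{equation}\label{eq:greedy}
\expost(\feas,\dist^q)=\sum_i\eta_i(q)\,h_{D_i}(q_i).
\end{equation}

\paragraph{Thresholds and Prophet Inequalities.}
A free-order algorithm inspects the elements in an order of its choice, and it accepts or rejects each one irrevocably on inspection. Let $\freeorder(\feas,\dist)$ be its best expected value. For single selection this is the \emph{order-selection} problem.

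\begin{lemma}\label{lem:free}
For every matroid, $\freeorder(\feas,\dist)\ge\thr(\feas,\dist)$. For single selection, equality holds.
\end{lemma}

\begin{proof}
Given $q$, inspect the elements in the order above, and accept $i$ if it is feasible and $U_i\le q_i$. This earns the right side of~\eqref{eq:greedy}.

For single selection, the optimal continuation after a sequence of rejections depends only on which elements remain. Hence some optimal algorithm uses a fixed order $\prec$ and fixed thresholds \citep{H83}. If $i$ passes its threshold with probability $q_i$, this algorithm earns $\sum_ih_{D_i}(q_i)\prod_{j\prec i}(1-q_j)$. That is the value of one particular selection rule for $\dist^q$, so it is at most $\expost(\feas,\dist^q)$.
\end{proof}

\section{Relating CICS and BCS}\label{sec:relate}

We first turn thresholds into commitments.

\begin{lemma}\label{lem:to-commit}
Let $\inst=(\feas,\mset)$ be an instance with a matroid constraint. For every $q\in[0,1]^n$, one can efficiently compute a committing policy with utility at least $\expost(\feas,(\dist^*)^q)$.
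\end{lemma}

\begin{proof}
For each $i$, take the local policy that Lemma~\ref{lem:local} gives for $q_i$. Visit the elements in decreasing order of $h_{\mc_i}(q_i)/q_i$, omitting those with $q_i=0$. If $i$ is not spanned by the elements chosen so far, run its local policy, and choose $i$ if that policy accepts. At the end, accept the chosen set. This policy is committing.

Sample the outcomes of all local policies in advance. The elements chosen before $i$ have the same span as the earlier elements whose local policies would accept. Each earlier $j$ is such an element independently with probability at most $q_j$. So the local policy of $i$ is run with probability at least $\eta_i(q)$, and this event is independent of its outcome. The utility is therefore at least $\sum_i\eta_i(q)h_{\mc_i}(q_i)$. Now apply~\eqref{eq:greedy}.
\end{proof}

Next we show that commitments can be as weak as thresholds.

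\begin{lemma}\label{lem:hard}
Let $\feas$ be a matroid and let $\dist$ have finite support. There is an instance $\inst=(\feas,\mset)$, with acyclic MDPs and zero costs, such that $\opt(\inst)\ge\expost(\feas,\dist)$ and every committing policy has utility at most $\thr(\feas,\dist)$.
\end{lemma}

\begin{proof}
Let $z_1<\dots<z_K$ be the support of $D_i$. The MDP $\mc_i$ has non-terminal states $s_1,\dots,s_K$ and root $s_1$. We generate its transitions from a hidden draw $X_i\sim D_i$, so that being at $s_k$ means $X_i\ge z_k$. State $s_k$ offers the following free actions.
\begin{itemize}
\item \textsf{stop} leads to a terminal state of value $\E[X_i\mid X_i\ge z_k]$.
\item \textsf{test}, available for $k<K$, leads to $s_{k+1}$ if $X_i>z_k$. Otherwise it leads to a terminal state of value $0$.
\end{itemize}

\emph{Committing policies.} Draw the action at every state in advance, and let $s_k$ be the first state of $\mc_i$ at which \textsf{stop} is drawn. Put $q_i=\Pr[X_i\ge z_k]$. Conditioned on these draws, the terminal values that the MDPs would reach have distribution $\dist^q$. No policy earns more than the best feasible set of these values. Hence the utility is at most $\thr(\feas,\dist)$.

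\emph{An adaptive policy.} Start with $N=[n]$. Scan all pairs $(z,i)$ with $z$ in the support of $D_i$, in increasing order of $z$, breaking ties by index. If $i\in N$ and $i$ is spanned by $N\setminus\{i\}$, find out whether $X_i=z$, and if so remove $i$ from $N$.

This step can always be carried out. The set $N$ only shrinks, so $i$ was also spanned at each of its earlier pairs, and it passed a test at each of them. Thus $\mc_i$ is at the state for $z$. One \textsf{test} answers the question, and none is needed if $z$ is the top value.

An element is removed exactly when it is spanned by the other remaining elements at the pair $(X_i,i)$. This is reverse greedy, so the final $N$ is a maximum-weight basis for $X$. Play \textsf{stop} in every $i\in N$ and accept $N$. The terminal value of each $i\in N$ is the expectation of $X_i$ given the whole history, and the history determines $N$. The utility is therefore $\E\big[\sum_{i\in N}X_i\big]=\expost(\feas,\dist)$.
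\end{proof}

\begin{theorem}\label{thm:equal}
For every matroid $\feas$, we have $\comgap(\feas)=\thrgap(\feas)$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:to-commit} and~\ref{lem:whittle}, the best committing policy for any instance has utility at least
\[
\thr(\feas,\dist^*)\ge\thrgap(\feas)\cdot\expost(\feas,\dist^*)\ge\thrgap(\feas)\cdot\opt(\inst).
\]
The reverse inequality follows from Lemma~\ref{lem:hard} and Fact~\ref{fact:finite}.
\end{proof}

Let $\Gamma_{\mathrm{OS}}$ be the infimum of $\freeorder/\expost$ over all single-selection BCS instances, of any size. \citet{PT26} prove that $\Gamma_{\mathrm{OS}}\ge0.74500001$. The i.i.d.\ instances of \citet{HK82} and \citet{K86} show that $\Gamma_{\mathrm{OS}}\le\Gamma_\star<0.7455$. Theorem~\ref{thm:equal} and Lemma~\ref{lem:free} now give the following.

\begin{corollary}\label{cor:single}
The infimum of $\comgap(\inst)$ over all single-selection instances is exactly $\Gamma_{\mathrm{OS}}$. In particular, it lies between $0.745$ and $0.7455$.
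\end{corollary}

\section{The Threshold Gap of Matroids}\label{sec:matroid}

This section concerns BCS only, and it proves the following theorem.

\begin{theorem}\label{thm:main}
For every matroid $\feas$ and every $\dist$, we have $\thr(\feas,\dist)\ge0.7\cdot\expost(\feas,\dist)$.
\end{theorem}

Theorem~\ref{thm:equal} and Lemma~\ref{lem:free} then give two consequences.

\begin{corollary}\label{cor:matroid}
Every matroid has commitment gap at least $0.7$. Every matroid also admits a $0.7$ free-order prophet inequality in which the order and the quantile thresholds are fixed before any value is seen.
\end{corollary}

By Fact~\ref{fact:finite} we may assume that $\dist$ has finite support. Throughout the section,
\[
\gamma=\frac7{10},\qquad\lambda=1-\gamma=\frac3{10},\qquad\mu=\frac\lambda\gamma=\frac37 .
\]

\subsection{A Separable Bound on the Expected Rank}

\begin{definition}[Profiles]
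A \emph{profile} is a nonincreasing step function $a:[0,1]\to[0,1]$. We write $A(w)=\int_0^wa(u)\dd u$ and $x=A(1)$. Profiles $a_1,\dots,a_n$ are \emph{admissible} if
\begin{equation}\label{eq:border}
\sum_iA_i(w_i)\le R(w)\qquad\text{for all }w\in[0,1]^n .
\end{equation}
\end{definition}

Condition~\eqref{eq:border} is the matroid form of the condition of \citet{B91}, and the prophet satisfies it. To see this, let $B$ be the greedy basis for $X$, with ties broken by index, and put $a_i(u)=\Pr[i\in B\mid U_i=u]$. Each $a_i$ is a profile. The left side of~\eqref{eq:border} is the expected size of $B\cap\{i:U_i\le w_i\}$, which is an independent subset of $\{i:U_i\le w_i\}$. So these profiles are admissible, and
\begin{equation}\label{eq:prophet}
\expost(\feas,\dist)=\sum_i\int_0^1g_i(u)a_i(u)\dd u .
\end{equation}

\begin{lemma}[\citealp{DRY11}]\label{lem:concave}
The function $\rho(z)=R(1-e^{-z_1},\dots,1-e^{-z_n})$ is concave on $\R_{\ge0}^n$.
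\end{lemma}

\begin{proof}
Let $Z$ contain a Poisson number of copies of each $i$, with mean $z_i$, so that $\rho(z)=\E[r(Z)]$. For all $i$ and $j$, including $i=j$,
\[
\partial_i\partial_j\rho=\E\big[r(Z+i+j)-r(Z+i)-r(Z+j)+r(Z)\big].
\]
The bracket is $-1$ if $i$ and $j$ lie in the same parallel class of non-loops after $Z$ is contracted, and it is $0$ otherwise. The Hessian is thus $-\E\big[\sum_C\one_C\one_C^\top\big]$, summed over these classes $C$, which is negative semidefinite.
\end{proof}

\begin{lemma}\label{lem:mix}
Let $a_1,\dots,a_n$ be admissible, and let $w_i\in[0,1)$ and $s_i\in(0,1]$. If $p_i=1-(1-w_i)^\lambda s_i^{\gamma x_i}$ for all $i$, then
\[
R(p)\ge\gamma\sum_i\big(\mu A_i(w_i)+x_i(1-s_i)\big).
\]
\end{lemma}

\begin{proof}
Taking $w=\one_S$ in~\eqref{eq:border} gives $\sum_{i\in S}x_i\le r(S)$ for every $S$. So $(x_i)_i$ lies in the matroid polytope, and there is a random independent set $I$ with $\Pr[i\in I]=x_i$.

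Let $z_i=-\ln(1-w_i)$, and let $z^I_i=-\one[i\in I]\ln s_i$. Then $-\ln(1-p_i)=\lambda z_i+\gamma\E[z^I_i]$. By Lemma~\ref{lem:concave},
\[
R(p)\ge\lambda\rho(z)+\gamma\E[\rho(z^I)]=\lambda R(w)+\gamma\E\Big[\sum_{i\in I}(1-s_i)\Big].
\]
Now apply~\eqref{eq:border}.
\end{proof}

Lemma~\ref{lem:mix} lets each element choose its own pair $(w_i,s_i)$. The element is present with probability $p_i$, and in return it is credited with a share of the rank that does not depend on the choices of the others.

\subsection{Choosing the Threshold of One Element}\label{sec:one}

Fix a profile $a$ with $x>0$, and drop the index $i$. We construct a random quantile for this element in three steps.

\paragraph{The path.}
Consider the graph of $s=(1-w)a(w)$, with vertical segments added at its jumps and from $(0,1)$ down to $(0,a(0+))$. Keep the part with $s>0$. This is a polygonal path, and with the convention $a(0-)=1$ its points satisfy
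\begin{equation}\label{eq:path}
(1-w)\,a(w+)\le s\le(1-w)\,a(w-).
\end{equation}
Along the path, the quantity
\begin{equation}\label{eq:t}
t=\mu A(w)+x(1-s)
\end{equation}
increases continuously and strictly from $0$ towards $(1+\mu)x$. So every $t\in[0,x]$ determines a point $(w(t),s(t))$ with $w(t)<1$ and $s(t)>0$. Define
\[
P(t)=1-(1-w(t))^\lambda\,s(t)^{\gamma x}.
\]
On each segment, either $w$ is constant or $1/(1-w)=a(w)/s$. In both cases
\begin{equation}\label{eq:Pprime}
\frac{\dd P}{1-P}=\frac{\lambda\dd w}{1-w}-\frac{\gamma x\dd s}{s}=\frac{\gamma}{s}\big(\mu a(w)\dd w-x\dd s\big)=\frac\gamma s\dd t .
\end{equation}

\paragraph{Flattening the tail.}
Let $(w_0,s_0)$ be the point with $t=x$, and let $c=s_0/(1-w_0)$. By~\eqref{eq:t},
\begin{equation}\label{eq:end}
\mu A(w_0)=xs_0=xc(1-w_0).
\end{equation}
In particular $w_0>0$. By~\eqref{eq:path} we have $0<c\le1$, with $a\ge c$ before $w_0$ and $a\le c$ after it. Put
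\[
L=w_0+\frac{x-A(w_0)}{c}\le1 .
\]
Let $\tilde a$ equal $a$ on $[0,w_0)$, equal $c$ on $[w_0,L]$, and equal $0$ after $L$. This is a profile with integral $x$. The difference $\tilde a-a$ is nonnegative before $L$ and nonpositive after it. Hence every nonincreasing $g$ satisfies
\begin{equation}\label{eq:flatten}
\int_0^1g\,\tilde a\ge\int_0^1g\,a .
\end{equation}

\paragraph{The random quantile.}
For $b\in[0,1]$, let $u(b)$ be the length of $\{\tilde a>b\}$, and define
\[
\beta(b)=\int_b^1u(b')\dd b'=\int_0^1(\tilde a-b)^+,\qquad
\tau(b)=\gamma\,\frac{1-P(\beta(b))}{s(\beta(b))}.
\]
Note that $\beta(0)=x$. Since $\beta'=-u$, equation~\eqref{eq:Pprime} gives
\begin{equation}\label{eq:activation}
\int_b^1\tau(b')u(b')\dd b'=P(\beta(b)).
\end{equation}
We would like to draw $b$ with density $\tau$ and use the quantile $q=u(b)$. The next lemma, proved in Section~\ref{sec:load}, says that this is possible.

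\begin{lemma}[Load]\label{lem:load}
For every profile with $x>0$, we have $\int_0^1\tau(b)\dd b\le1$.
\end{lemma}

With the leftover probability we set $q=0$. We also set $q=0$ whenever $x=0$.

\begin{lemma}\label{lem:value}
Let $a_1,\dots,a_n$ be admissible, and draw $q_1,\dots,q_n$ independently as above. Then
\[
\E_q\big[\expost(\feas,\dist^q)\big]\ge\gamma\sum_i\int_0^1g_i\,a_i .
\]
\end{lemma}

\begin{proof}
Draw $q$, and then draw $Y\sim\dist^q$. The $Y_i$ are independent, so the left side equals $\int_0^\infty R(p(z))\dd z$, where $p_i(z)=\Pr[Y_i>z]$. Elements with $x_i=0$ have $p_i(z)=0$ and contribute nothing to the right side; for them we take $(w_i,s_i)=(0,1)$ in Lemma~\ref{lem:mix}. For the other elements, put
\[
t_i(z)=\int_0^1u_i(b)\,\one\big[F_{D_i}(u_i(b))>z\big]\dd b .
\]
On the interval where $u_i(b)>0$, the value $F_{D_i}(u_i(b))$ is nondecreasing in $b$. So the indicator selects an upper part of this interval. If that part starts at $b_z$, then $t_i(z)=\beta_i(b_z)$, and~\eqref{eq:activation} gives $p_i(z)=P_i(t_i(z))$.

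Apply Lemma~\ref{lem:mix} at the points $(w_i(t_i(z)),s_i(t_i(z)))$. By~\eqref{eq:t}, it gives $R(p(z))\ge\gamma\sum_it_i(z)$. Finally, by~\eqref{eq:flatten},
\[
\int_0^\infty t_i(z)\dd z=\int_0^1h_{D_i}(u_i(b))\dd b=\int_0^1g_i\,\tilde a_i\ge\int_0^1g_i\,a_i . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:value} to the prophet's profiles and use~\eqref{eq:prophet}. Some realization of $q$ does at least as well as the average.
\end{proof}

\subsection{Bounding the Load}\label{sec:load}

The proof of Lemma~\ref{lem:load} uses two estimates. The first controls the density $\tau(b)$ for $b\ge c$.

\begin{lemma}\label{lem:pointwise}
Let $(w,s)$ lie on the path, and let $u\in[0,1]$ and $b\in(0,1]$ satisfy $A(u)-bu=\mu A(w)+x(1-s)$. Then
\[
\Big(1-\frac{A(u)}x\Big)\Big(\frac1s-1\Big)\le\frac3{16}\ln\frac1b .
\]
\end{lemma}

\begin{proof}
Write $m=A(u)/x$ and $m_1=A(w)/x$. We may assume $s<1$ and $m<1$. The hypothesis reads
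\begin{equation}\label{eq:balance}
1-s=m-b\,\frac ux-\mu m_1 .
\end{equation}
Since $u\ge A(u)=xm$, we get $1-s\le m(1-b)$, and in particular $m>0$. Therefore
\[
m_*:=\frac{m(1-s)}{m+1-s}\qquad\text{satisfies}\qquad\frac{1-s}{2-b}\le m_*<m .
\]
We claim that at least one of the following holds:
\[
\text{(i)}\quad1-s\le m\Big(1-\frac bs\Big),\qquad\qquad\text{(ii)}\quad1-s\le m(1-b)-\mu m_* .
\]
If $m_1\ge m_*$, then (ii) follows from~\eqref{eq:balance} and $u\ge xm$.

Suppose instead that $m_1<m_*$, so that $w<u$. By~\eqref{eq:path}, $a\le s/(1-w)$ on $(w,u)$. Hence $u-w\ge x(m-m_1)(1-w)/s$. We also have $w\ge A(w)=xm_1$. Since $A$ is concave, $A(w)\ge wx$, that is, $w\le m_1$. Together these give
\[
\frac ux\ge m_1+\frac{(m-m_1)(1-m_1)}s\ge\frac{m-m_1(m+1-s)}s .
\]
Substituting into~\eqref{eq:balance} bounds $1-s$ by an affine function of $m_1\in[0,m_*]$. Its values at the two endpoints are the right sides of (i) and (ii). This proves the claim.

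\emph{Case (i).} Here $s>b$ and $1>m\ge(1-s)/(1-b/s)$, which forces $s^2>b$. Put $k=\ln(1/s)$, $l=\ln(s^2/b)$ and $\varphi(z)=1-e^{-z}$. Then
\[
(1-m)\Big(\frac1s-1\Big)\le\frac{(1-s)(1-b/s^2)}{1-b/s}=\frac{\varphi(k)\varphi(l)}{\varphi(k+l)}=\Big(\frac1{\varphi(k)}+\frac1{\varphi(l)}-1\Big)^{-1}.
\]
Now $1/\varphi(z)=\frac12+\frac12\coth\frac z2\ge\frac12+\frac1z$. By this and Cauchy--Schwarz, the last expression is at most
\[
\Big(\frac1k+\frac1l\Big)^{-1}\le\frac{2k+l}{(1+\sqrt2)^2}=\frac{\ln(1/b)}{3+2\sqrt2}\le\frac3{16}\ln\frac1b .
\]

\emph{Case (ii).} Put $\delta=1-b$. Using $m_*\ge(1-s)/(1+\delta)$ and $\mu=\frac37$, we obtain $1-s\le md$, where
\[
d=\frac{7\delta(1+\delta)}{10+7\delta}\le\frac34\delta+\frac3{32}\delta^2\le1-b^{3/4}.
\]
The first inequality is equivalent to $21\delta^2-26\delta+16\ge0$, which holds because the discriminant is negative. The second holds because every term in the binomial series of $1-(1-\delta)^{3/4}$ is nonnegative. Consequently
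\[
(1-m)\Big(\frac1s-1\Big)\le\frac{m(1-m)d}{1-md}=\frac{d}{\frac1m+\frac{1-d}{1-m}}\le\frac d{(1+\sqrt{1-d})^2}=\tanh\Big(\frac14\ln\frac1{1-d}\Big).
\]
Since $\tanh z\le z$ and $1-d\ge b^{3/4}$, this is at most $\frac3{16}\ln\frac1b$.
\end{proof}

The second estimate controls the endpoint of the path.

\begin{lemma}\label{lem:endpoint}
Let $\ell\ge0$, $0<y\le\gamma$ and $0\le w\le y/(\lambda+y)$. Put $G=\frac{19}{16}+\frac{27}{112}e^\ell+\frac3{16}\ell$. Then
\[
1-(1-w)^{\lambda+y}e^{-y\ell}-(\lambda+y)w\le y(G-1).
\]
\end{lemma}

\begin{proof}
The function $\Delta(\ell)=G-1-\ell$ is convex, and its minimum is at $e^\ell=91/27$. Therefore
\[
\Delta(\ell)\ge1-\frac{13}{16}\ln\frac{91}{27}>0.012\quad\text{for all }\ell,\qquad\quad
\Delta(\ell)\ge\Delta(\tfrac12)>0.17\quad\text{for }\ell\le\tfrac12 .
\]

Since $\lambda+y\le1$, the left side of the claim is convex in $w$. It suffices to check the two endpoints. At $w=0$ it equals $1-e^{-y\ell}\le y\ell\le y(G-1)$.

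At $w=y/(\lambda+y)$ the claim is $1-(1+y/\lambda)^{-(\lambda+y)}e^{-y\ell}\le yG$. This is immediate if $yG\ge1$. Otherwise it is equivalent to
\[
(\lambda+y)\ln\Big(1+\frac y\lambda\Big)+y\ell\le-\ln(1-yG).
\]
Because $(1+z)\ln(1+z)\le z+z^2/2$ for $z\ge0$, the left side is at most $y+\frac53y^2+y\ell$. The right side is at least $yG+\frac12y^2G^2+\frac13y^3G^3$. So it is enough to prove
\[
\Big(\frac53-\frac{G^2}2\Big)y-\frac{G^3}3y^2\le\Delta(\ell).
\]
For every $y\ge0$, the left side here is at most
\[
Q(G)=\frac3{4G^3}\Big[\Big(\frac53-\frac{G^2}2\Big)^+\Big]^2 ,
\]
which is nonincreasing in $G$. Moreover, $G$ increases with $\ell$. If $\ell\le\frac12$, then $G\ge\frac{10}7$ and $Q(G)<0.11<\Delta(\ell)$. If $\ell\ge\frac12$, then $G>1.678$ and $Q(G)<0.011<\Delta(\ell)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:load}]
Let $T=\int_0^1\tau(b)\dd b$, $y=\gamma x$ and $\ell=\ln(1/c)$. We have
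\begin{equation}\label{eq:split}
L(T-\gamma)=\int_0^1(\tau(b)-\gamma)\,u(b)\dd b+\int_0^1(\tau(b)-\gamma)(L-u(b))\dd b .
\end{equation}
By~\eqref{eq:activation} and $\beta(0)=x$, the first integral equals $P(x)-y$.

The second integrand vanishes for $b<c$, where $u(b)=L$. For $b\ge c$ we have $u(b)\le w_0$, and so $\beta(b)=A(u(b))-b\,u(b)$. Since $\tilde a\ge c$ on $(0,L)$,
\[
0\le L-u(b)\le\frac{x-A(u(b))}c .
\]
Also $\tau(b)-\gamma\le\gamma\big(1/s(\beta(b))-1\big)$. By Lemma~\ref{lem:pointwise}, the second integral is at most
\[
\frac yc\cdot\frac3{16}\int_c^1\ln\frac1b\dd b=\frac3{16}\,y\,(e^\ell-1-\ell).
\]

Next, the definition of $L$ and~\eqref{eq:end} give
\[
\lambda L=\lambda w_0+\mu ye^\ell-y(1-w_0).
\]
Subtract this from~\eqref{eq:split}, and use $\gamma+\lambda=1$ and $\mu-\frac3{16}=\frac{27}{112}$. With $G$ as in Lemma~\ref{lem:endpoint}, we get
\begin{equation}\label{eq:final}
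L(T-1)\le P(x)-(\lambda+y)w_0-y(G-1).
\end{equation}
Since $s_0=c(1-w_0)$, we have $P(x)=1-(1-w_0)^{\lambda+y}e^{-y\ell}$. Finally, $A(w_0)\ge cw_0$ and~\eqref{eq:end} give $\lambda w_0\le y(1-w_0)$, that is, $w_0\le y/(\lambda+y)$. Lemma~\ref{lem:endpoint} shows that the right side of~\eqref{eq:final} is nonpositive. Hence $T\le1$.
\end{proof}

\section{Computing a Committing Policy}\label{sec:compute}

We assume that the MDPs are given explicitly with rational data, and that the matroid is given by an independence oracle.

\begin{theorem}\label{thm:compute}
Given an instance $\inst$ with a matroid constraint and $\eps>0$, a randomized algorithm running in time polynomial in the input size and $1/\eps$ outputs a committing policy whose expected utility is at least $(0.7-\eps)\opt(\inst)$.
\end{theorem}

\begin{proof}
We lose $O(\eps)$ in the ratio and rescale $\eps$ at the end. Delete all loops. Let $E^*=\expost(\feas,\dist^*)$ and $H=\max_ih_{\mc_i}(1)$, and let $V$ be the largest terminal value. If $H=0$, then $\opt(\inst)=0$ by Lemma~\ref{lem:whittle}, so assume $H>0$. Since $h_{\mc_i}(1)$ is the mean of the $i$-th surrogate distribution, $H\le E^*$.

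\emph{Discretizing the surrogate distributions.} Take the grid consisting of $0$ and the powers $1,(1+\eps)^{-1},(1+\eps)^{-2},\dots$, down to the first one below $\eps H/(nV)$. It has polynomial size, because $H$ is the value of a linear program. Evaluate $h_{\mc_i}$ on the grid by Lemma~\ref{lem:local}, and let $\hat h_i$ be the linear interpolation. Let $\hat\dist$ be the product distribution with $h_{\hat D_i}=\hat h_i$. Concavity, monotonicity and $h_{\mc_i}(q)\le qV$ give
\[
(1-\eps)h_{\mc_i}(q)-\frac{\eps H}n\le\hat h_i(q)\le h_{\mc_i}(q).
\]
Consider the rule that looks at $U_1,\dots,U_n$ and selects the greedy basis for $\dist^*$. Let $u_i^*(b)$ be the measure of the set of $u$ for which it selects $i$ with probability more than $b$ given $U_i=u$. The rule earns $\sum_i\int_0^1h_{\mc_i}(u_i^*(b))\dd b=E^*$ on $\dist^*$, and it earns $\sum_i\int_0^1\hat h_i(u_i^*(b))\dd b$ on $\hat\dist$. Hence $\expost(\feas,\hat\dist)\ge(1-2\eps)E^*$.

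\emph{Estimating the profiles.} The prophet's profiles $a_i$ for $\hat\dist$ are constant on the grid cells. Estimate each value to within $\eps/(2n)$ by sampling; polynomially many samples make all estimates accurate with probability at least $1-\eps$. Subtract $\eps/(2n)$, truncate to $[0,1]$, and take running minima. When the estimates are accurate, this yields profiles $\hat a_i$ with $a_i-\eps/n\le\hat a_i\le a_i$. They are admissible, and using them in~\eqref{eq:prophet} loses at most $\sum_i(\eps/n)\hat h_i(1)\le\eps E^*$.

\emph{Sampling the quantiles.} Apply Section~\ref{sec:one} to each $\hat a_i$. The path has polynomially many segments with rational endpoints. The quantile $q_i$ is either $0$ or the right endpoint of a step of the flattened profile. By~\eqref{eq:activation}, the probability of each such endpoint is an increment of $P_i$ divided by that endpoint. Polynomial precision therefore suffices to sample $q_i$ within total variation distance $\eps/n$.

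Output the policy of Lemma~\ref{lem:to-commit} for $q$. Its utility is at least $\expost(\feas,(\dist^*)^q)\ge\expost(\feas,\hat\dist^q)$. The last quantity always lies in $[0,E^*]$, by Lemmas~\ref{lem:to-commit} and~\ref{lem:whittle}, so the sampling errors cost $O(\eps)E^*$. By Lemma~\ref{lem:value}, the expected utility is at least $(0.7-O(\eps))E^*$, and $E^*\ge\opt(\inst)$.
\end{proof}

For single selection we can do better. After the first step above, run the approximation scheme of \citet{SS21}, which finds an order and thresholds earning at least $(1-\eps)\freeorder(\feas,\hat\dist)$. The proof of Lemma~\ref{lem:free} turns these into quantiles $q$, and Lemma~\ref{lem:to-commit} turns $q$ into a committing policy. For every fixed $\eps>0$, this gives a $(\Gamma_{\mathrm{OS}}-\eps)$-approximation in polynomial time. By Corollary~\ref{cor:single}, no committing policies can guarantee a ratio above $\Gamma_{\mathrm{OS}}$.

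\end{document}
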